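\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{situ}[thm]{Situation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\wh}{\widehat}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}

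\title{Heights of Hodge Loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a one-parameter family of smooth projective varieties over a number field, with large monodromy and with one local monodromy operator of infinite order. We bound the height of a parameter at which the fibre acquires extra algebraic cycles by a fixed power of its degree. The bound is effective and does not require the family to be of Shimura type. It applies to all Noether-Lefschetz points in such families of surfaces in $\PP^3$, and to all fibres with decomposable motive in symplectic families. For most degenerations it gives an effective open image theorem. The proof uses the arithmetic Hodge index theorem on level covers in place of $G$-functions.
\end{abstract}

\tableofcontents

\subsection*{Preamble}

We fix a number field $K \subset \Qb \subset \C$ and write $\Gal_L = \Gal(\Qb/L)$. Throughout, $S$ is a smooth geometrically connected curve over $K$ with smooth completion $\overline{S}$. The points of $\overline{S} \setminus S$ are called cusps. We fix a Weil height $h$ attached to an ample divisor on $\overline{S}$, and put $\deg x = [K(x):K]$. The constants in $\ll$ and $O(\cdot)$ depend only on the family under discussion and on choices made once for it. The same holds for the threshold implicit in the phrase ``large $\ell$''. All of these constants are effective.

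\section{Introduction}

Let $f : X \to S$ be a smooth projective family over $K$. Its Hodge locus is the set of parameters at which the cohomology of the fibre has more Hodge tensors than it has in general. Urbanik \cite{U} estimates the degree of the part of this locus defined by classes of a given size. Over a number field there is a finer question. The parameters at which the fibre has extra algebraic cycles fall into Galois orbits, and each orbit has both a degree and a height.

\begin{quote}
\textbf{Question:} Is the height of such a point bounded by a power of its degree?
\end{quote}

Bounds of this form are the main arithmetic input in the usual approach to the Zilber-Pink conjecture, for which see \cite{BKU, DO}. They are of interest even for points of degree one. Cadoret and Tamagawa \cite{CT} showed that only finitely many exceptional points have bounded degree, but their proof rests on the finiteness theorems of Faltings and does not bound the heights.

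We answer the Question for families that degenerate. For divisor classes on surfaces in $\PP^3$, for instance, any degeneration with monodromy of infinite order will do.

\subsection{Applications}

We write $\V \subset R^i f_* \Z/\mathrm{tor.}$ for the \emph{variable part} of the cohomology: the orthogonal complement, in the primitive cohomology, of the monodromy invariants. Its fibre is denoted $V$, its rank $m$, and its polarization $Q$. We write $\Gamma \subset \GL(V)$ for the monodromy group and $\bH$ for the identity component of its Zariski closure. All exponents below are expressed through
\[ b = \dim \bH, \qquad \kappa = (2b+3)(b+2). \]

\subsubsection{Noether-Lefschetz Loci}

Suppose the fibres are surfaces and $i = 2$. Call $x \in S(\Qb)$ a Noether-Lefschetz point if $\V_x$ contains a non-zero Hodge class.

\begin{thm}[\textbf{Height Bound}]
\label{NLthm}
Suppose that $\bH = \SO(V)$, that the Hodge numbers of $\V$ satisfy $h^{1,1} \geq 2h^{2,0} + 3$, and that the local monodromy at some cusp has infinite order. Then every Noether-Lefschetz point satisfies
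\[ h(x) \ll (\deg x)^{\kappa+1}. \]
\end{thm}

The inequality on Hodge numbers holds for the primitive cohomology of surfaces of any degree $d \geq 4$ in $\PP^3$. Here is a concrete case.

\begin{cor}
\label{pencilcor}
Let $d \geq 4$, and let $G_1, G_{d-1}$ be forms over $K$ defining a plane and a smooth surface of degree $d-1$ which meet transversally. Let $F$ be a form of degree $d$ over $K$, outside a proper Zariski closed set. If $x \in \Qb$ and the surface
\[ G_1 G_{d-1} + xF = 0 \]
is smooth of Picard number at least two, then $h(x) \ll (\deg x)^{\kappa+1}$.
\end{cor}

\subsubsection{Split Jacobians and Split Motives}

Now let $i$ be odd. Say that $x \in S(\Qb)$ is \emph{split} if $\V_{x,\Q}$ has an idempotent endomorphism other than $0$ and $1$ which is absolute Hodge, for example one induced by an algebraic correspondence. When $\V = R^1 f_* \Z$ for a family of curves, this means that the Jacobian of $X_x$ is not simple.

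\begin{thm}[\textbf{Height Bound}]
\label{splitthm}
Suppose that $\bH = \Sp(V)$ and that the local monodromy at some cusp has infinite order. Then every split point satisfies $h(x) \ll (\deg x)^{\kappa+1}$.
\end{thm}

The hypotheses hold for every Lefschetz pencil with fibres of odd dimension $i$ and non-zero vanishing cohomology.

\subsection{The General Case}

\subsubsection{Variational Setup}

\begin{situ}
\label{sit}
The group $\bH$ is absolutely almost simple, and $s_0$ is a cusp at which the local monodromy $T$ has infinite order.
\end{situ}

Replacing $S$ by a finite \'etale cover and enlarging $K$ changes $\max\{1,h\}$ and $\deg$ by bounded factors. We make such a change once, keeping the pullback of $\V$, so that $s_0$ is $K$-rational, $T = \exp N$ is unipotent, and $\Gamma$ is as in Lemma \ref{strongapprox}. By an \emph{isotropic step} we mean a non-zero totally isotropic member of the weight filtration of $N$.

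\subsubsection{Open Image}

For most $N$ we can treat all tensors at once.

\begin{thm}[\textbf{Effective Open Image}]
\label{openthm}
In Situation \ref{sit}, suppose that either
\begin{itemize}
\item[-] $\bH = \Sp(V)$ and $N$ has rank at least $2$; or
\item[-] $\bH = \SO(V)$ with $m \geq 9$, and some isotropic step has dimension $u$ with $2 \leq u \leq (m-3)/2$.
\end{itemize}
Then there is an effective constant $c$ with the following property. For every $x \in S(\Qb)$ with $h(x) \geq c(\deg x)^{\kappa+1}$, there is a prime $\ell \leq c (\deg x) \log(2\deg x)$ such that the image of $\Gal_{K(x)}$ in $\GL(\V_x \otimes \Q_\ell)$ contains an open subgroup of $\bH(\Q_\ell)$.
\end{thm}

At such a point every absolute Hodge tensor on $\V_x$ is fixed by $\bH$. In particular this holds for every tensor coming from an algebraic cycle on a power of $X_x$. The theorem applies to the pencils of Corollary \ref{pencilcor}.

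\subsubsection{From Hodge Loci to Level Covers}

Fix a tensor construction $\W = \V^{\otimes a} \otimes (\V^{\vee})^{\otimes a'}$ with fibre $W$. Each $\W \otimes \Z_\ell$ is a lisse sheaf on the $K$-curve $S$. Let $\cD$ be the decomposition group at $s_0$, that is, the absolute Galois group of the completion of $K(S)$ at $s_0$. Taking a tangential base point at $s_0$, we let both $\Gamma$ and $\cD$ act on $W/\ell$.

\begin{defn}
A subspace of $W/\ell$ is \emph{separated} if its $\Gamma$-orbit is not contained in a single $\cD$-orbit. A subspace of $\W_x/\ell$ is separated if it becomes so after parallel transport along a path in $S(\C)$. The choice of path does not matter.
\end{defn}

\begin{thm}[\textbf{General Height Bound}]
\label{mainthm}
In Situation \ref{sit} there are a finite set $\Sigma$ of places of $\Q$ and a constant $\lambda_0$ with the following property. Let $L \supset K$ be a number field with $s$ places above $\Sigma$, let $x \in S(L)$, and let $\lambda \geq \lambda_0$. Suppose that for at least $\max\{s, b+3\}$ primes $\ell \in [\lambda, 2\lambda]$ there is a saturated $\Gal_L$-stable submodule $\Lambda_\ell \subset \W_x \otimes \Z_\ell$ with separated reduction. Then
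\[ h(x) \ll \lambda^{\kappa}. \]
In particular, if such a submodule exists for all large $\ell$, then $h(x) \ll [L:K]^{\kappa+1}$.
\end{thm}

No compatibility between the different $\Lambda_\ell$ is assumed. When they come from a Hodge class, the size of that class plays no role.

\subsection{A Sketch of the Ideas behind the Arguments}

The submodule $\Lambda_\ell$ lifts $x$, over $L$ itself, to a cover $Y_\ell \to \overline{S}$. The height of $x$ is essentially a sum over the places where $x$ is close to $s_0$, and we regard the terms of this sum as a probability measure on those places. At each of them the lift of $x$ is close to one point of $Y_\ell$ above $s_0$. The arithmetic Hodge index theorem shows that, when $h(x)$ is large, each Galois-stable set of such points receives its expected share of the measure. Applied to fibre products, it shows that events defined by different primes $\ell$ are nearly independent.

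At a finite place of good reduction where $x$ is close to $s_0$, inertia acts through a power of $T$. This forces the lift to be close to an unramified point of $Y_\ell$, and such points are rare. So almost all of the measure sits on the $s$ places above $\Sigma$. But a probability space with $s$ points cannot carry $s$ pairwise independent non-trivial events, and each separated subspace supplies one such event.

\subsection{Comparison with Other Work}

Earlier polynomial height bounds come from the $G$-function method of Andr\'e \cite{An}. Daw and Orr \cite{DO} treat abelian schemes with totally multiplicative degeneration. Papas \cite{Pa1} and Urbanik \cite{U2} treat general families, under conditions on the degeneration and on the endomorphisms of the special fibre or of one of its summands. That method needs algebraic relations among the periods which remain bounded at the cusp. Our argument needs only that $\cD$ has two orbits on a $\Gamma$-orbit, even if one of them contains almost every point. This is what allows a single divisor class and an arbitrary unipotent degeneration. Baldi, Binyamini and Urbanik \cite{BBU} show that algebraic Hodge generic points are dense, which is a statement of a different kind.

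For Shimura varieties there are now results without degeneration, due to OpenAI \cite{OAI1} for $\mathcal{A}_2$ and to Papas \cite{Pa2} for $Y(1)^3$. An effective Zilber-Pink theorem for mixed Shimura varieties has been announced \cite{OAI2}; we know of it only through its citation in \cite{ADEF}. We therefore claim no novelty for variations of Shimura type. Surfaces of degree at least five, and hypersurfaces of large degree in higher dimension, lie outside that class.

The theorems of \cite{CT}, and those of Ellenberg, Hall and Kowalski \cite{EHK}, also use level covers. They need no degeneration and allow one to prescribe $\ell$, but they are ineffective. Our argument is a relative of Runge's method, which Bilu and Parent \cite{BP} applied to integral points on modular curves. Our points need not be integral. Proposition \ref{equidist} is a form of the decomposition theorem of Weil, Sprind\v{z}uk and Bombieri \cite{Bo}, with polynomial dependence on the cover. Its proof uses the Hodge index theorem in the manner of Mumford \cite{Mu}, with Green functions supported on discs as in Bost \cite{Bost}.

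We do not prove the Zilber-Pink prediction, recalled in \cite{U}, that the Noether-Lefschetz locus of a Hodge generic curve is finite when $d \geq 5$. The usual strategy would also need a bound of Masser-W\"ustholz type for N\'eron-Severi lattices. We also say nothing when all local monodromy is finite, as happens for Lefschetz pencils of surfaces.

\section{Recollections on Monodromy}

\subsection{Strong Approximation}

Write $\Gamma_\ell$ for the image of $\Gamma$ in $\GL(V/\ell)$. For large $\ell$, let $\bH(\F_\ell)^+$ be the image in $\bH(\F_\ell)$ of the $\F_\ell$-points of the simply connected cover. It is quasi-simple and has bounded index. In the symplectic and orthogonal cases it is $\Sp(V/\ell)$ and $\Omega(V/\ell)$ respectively.

\begin{lem}
\label{strongapprox}
After replacing $\Gamma$ by a subgroup of finite index, $\Gamma_\ell = \bH(\F_\ell)^+$ for all large $\ell$, and $\Gamma$ surjects onto $\prod_{\ell \in I} \Gamma_\ell$ for every finite set $I$ of large primes.
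\end{lem}

\begin{proof}
We may assume $\Gamma \subset \bH(\Q)$. Since $\Gamma$ is finitely generated, it has finitely many subgroups of any given index. A subgroup of finite index therefore maps into $\bH(\F_\ell)^+$ for all large $\ell$. It maps onto that group by Nori's theorem \cite{No}; see \cite{Br} for effectivity. The simple quotients for different large primes are not isomorphic, so Goursat's lemma gives the last claim.
\end{proof}

\subsection{The Cusp}
\label{cuspsec}

The group $\cD$ acts on $V \otimes \Z_\ell$ by similitudes of $Q$. It normalizes inertia, and so scales $N$. Hence it preserves the weight filtration. We identify a step $U$ of this filtration with the corresponding saturated sublattice of $V$. Then $\cD$ preserves $U/\ell$.

Let $\cD_L \subset \cD$ be the decomposition group over $L$. For a finite \'etale cover of $S_L$ with fibre $O$, the geometric points of its completion above $s_0$ are the $T$-orbits in $O$. The ramification index of a point is the length of the orbit. So a $\cD_L$-stable subset $A \subset O$ gives a $\Gal_L$-stable set of points whose ramification indices add up to $|A|$.

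Choose $t : \overline{S} \to \PP^1$ with simple zeros, such that $s_0$ is a zero and no other cusp is. Put $\delta = \deg t$. Enlarging $K$, choose a finite set $B \subset \PP^1(K)$ containing $0$, $\infty$, the critical values of $t$, and the images of the cusps. Finally, choose $\Sigma \ni \infty$ so that over the $\Sigma$-integers of $K$:
\begin{itemize}
\item[-] $\overline{S}$ has a smooth projective model on which $t$ is finite;
\item[-] the cusps and the zeros of $t$ together form an \'etale divisor; and
\item[-] $f$ extends to a smooth projective family over the complement of the cusps.
\end{itemize}
On this complement $\W \otimes \Z_\ell$ is lisse away from $\ell$.

\section{Covers and their Branches}
\label{coversec}

Fix a number field $L \supset K$, a number $\tau \in L \setminus B$, and integers $n \geq 2$ and $e \geq 1$. For a place $v$ of $L$, let $|\cdot|_v$ extend the usual absolute value of $\Q_v$, and put $w_v = [L_v:\Q_v]/[L:\Q]$. Analytic spaces are taken over $\C_v$, in the sense of Berkovich when $v$ is finite.

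\subsection{Discs}

Put $c_v = 2$ if $v$ is archimedean. If $v \mid p$ with $p \leq n$, let $c_v$ be the least power of $p$ which is at least $np^{1/(p-1)}$. Otherwise put $c_v = 1$. Define
\[ r_v = c_v^{-e} \min\{1, |\beta|_v : \beta \in B \setminus \{0,\infty\}\}, \qquad r'_v = c_v^{-1} \min\{1, |\tau - \beta|_v : \beta \in B \setminus \{\infty\}\}. \]
Chebyshev's estimate gives $\sum_v w_v \log c_v \ll n$, so
\begin{equation}
\label{Rbounds}
R := \sum_v w_v \log \frac{1}{r_v} \ll en, \qquad R' := \sum_v w_v \log \frac{1}{r'_v} \ll n + h(\tau).
\end{equation}
Here $h(\tau)$ is the absolute logarithmic height.

Call $\varphi : Y \to \PP^1_L$ \emph{admissible} if $Y$ is a smooth projective geometrically connected curve, $\varphi$ is finite of degree at most $n$ and \'etale outside $B$, and the least common multiple of the ramification indices above $0$ is at most $e$. We also write $t$ for the coordinate on $\PP^1$.

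\begin{lem}
\label{disclem}
Let $\varphi$ be admissible and $v$ any place. Then $\varphi$ is a trivial cover over $\{|t - \tau|_v < r'_v\}$, and each connected component of $\varphi^{-1}\{|t|_v < r_v\}$ contains exactly one point of $\varphi^{-1}(0)$.
\end{lem}

\begin{proof}
An algebraic cover of degree at most $n$ which is \'etale over an open disc of radius $\sigma$ is trivial over the concentric open disc of radius $\sigma/c_v$. This is clear for archimedean $v$. For finite $v$ it is the theorem of Dwork and Robba \cite{DR} (see also \cite{BB}): the local branches converge in radius $\sigma$ if $p > n$, and in radius $\sigma/(np^{1/(p-1)})$ otherwise. The first claim follows.

Let $e' \leq e$ be the least common multiple of the ramification indices above $0$. Pull back along $t = z^{e'}$ and normalize. The result is \'etale over $|z|_v < (c_v^e r_v)^{1/e'}$, hence trivial over $|z|_v < r_v^{1/e'}$. So $\varphi^{-1}\{|t|_v < r_v\}$ is the quotient of a disjoint union of discs by $\mu_{e'}$. Its components correspond to the orbits of the centres, that is, to the points of $\varphi^{-1}(0)$.
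\end{proof}

\subsection{Equidistribution among Branches}

Let $y \in Y(L)$ satisfy $\varphi(y) = \tau$. If $|\tau|_v < r_v$, the \emph{branch of $y$ at $v$} is the point of $\varphi^{-1}(0)$ in the same component as $y$. For a $\Gal_L$-stable set $A \subset \varphi^{-1}(0)$, whether this branch lies in $A$ depends only on $v$. Put
\[ M(A) = \sum_{v :\ \textrm{branch in } A} w_v \log \frac{r_v}{|\tau|_v}, \qquad M = \sum_v w_v \log^+ \frac{r_v}{|\tau|_v} \ \geq\ h(\tau) - R. \]
Write $e_P$ for the ramification index at $P$, and put $e_A = \sum_{P \in A} e_P$.

\begin{prop}
\label{equidist}
For admissible $\varphi$ we have
\[ \left| M(A) - \frac{e_A}{\deg \varphi} M \right| \leq \log 3 + \sqrt{nRR'}. \]
\end{prop}

\begin{proof}
We use the symmetric pairing on integrable adelic divisors $\wh{E} = (E, (g_{E,v})_v)$ of \cite{Zh}, normalized by $[L:\Q]$. It satisfies \cite{CLT}
\begin{equation}
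\label{pairing}
\wh{E} \cdot \wh{F} = h_{\wh{F}}(E) + \sum_v w_v \int g_{E,v}\, c_1(\wh{F})_v.
\end{equation}
By the Hodge index theorem of Faltings and Hriljac, in the adelic form of \cite{YZ}, it is negative semi-definite on those $\wh{E}$ with $\deg E = 0$. This holds for any choice of integrable Green functions.

\vspace{0.5em}
\noindent \textbf{The divisors.} On $\PP^1$ let $\wh{0}$ and $\wh{\tau}$ be the points $0$ and $\tau$ with Green functions $\log^+(r_v/|t|_v)$ and $\log^+(r'_v/|t-\tau|_v)$. Evaluating with the sections $1/t$ and $1/(t-\tau)$ gives
\[ h_{\wh{0}}(0) = -R, \qquad h_{\wh{\tau}}(\tau) = -R'. \]
Let $\wh{D}_A$ be the divisor $\sum_{P \in A} e_P P$, with Green function $g_{A,v}$ equal to that of $\varphi^* \wh{0}$ on the components of $\varphi^{-1}\{|t|_v < r_v\}$ which meet $A$, and equal to zero elsewhere. If $A^c$ is the complement of $A$, then $\wh{D}_A + \wh{D}_{A^c} = \varphi^* \wh{0}$. Let $\Delta_v$ be the sheet through $y$ above $\{|t - \tau|_v < r'_v\}$. Let $\wh{y}$ be the point $y$, with Green function equal to that of $\varphi^* \wh{\tau}$ on $\Delta_v$ and to zero elsewhere.

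These adelic divisors are integrable. At almost all places their Green functions come from the closures of the divisors in a smooth model of $Y$. At the other finite places they are piecewise linear with rational data, and so come from a model. At archimedean places they define continuous semipositive metrics. The curvature measures are supported on the boundaries of the regions used to define them. In particular, $c_1(\wh{y})_v$ is a probability measure on $\partial \Delta_v$.

\vspace{0.5em}
\noindent \textbf{Self-intersections.} The functions $g_{A,v}$ and $g_{A^c,v}$ vanish where $|t|_v = r_v$, and each vanishes on the divisor of the other. By (\ref{pairing}),
\[ \wh{D}_A \cdot \wh{D}_{A^c} = 0, \qquad \wh{D}_A^2 = \wh{D}_A \cdot \varphi^* \wh{0} = -e_A R. \]
In the same way $\wh{y}^2 = \wh{y} \cdot \varphi^* \wh{\tau} = -R'$ and $(\varphi^* \wh{\tau})^2 = -R' \deg \varphi$. Put $\rho = e_A/\deg \varphi$ and
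\[ \wh{E} = (1-\rho) \wh{D}_A - \rho \wh{D}_{A^c}, \qquad \wh{F} = \wh{y} - \frac{1}{\deg \varphi} \varphi^* \wh{\tau}. \]
Both have degree zero, and
\[ \wh{E}^2 = -\rho(1-\rho) R \deg \varphi, \qquad \wh{F}^2 = -\left(1 - \frac{1}{\deg \varphi}\right) R'. \]
Cauchy-Schwarz gives $|\wh{E} \cdot \wh{F}| \leq \sqrt{nRR'}$.

\vspace{0.5em}
\noindent \textbf{The cross term.} The component containing $P$ has degree $e_P$ over the disc. So both the divisor and the Green functions of $\wh{E}$ push forward to zero, and $\wh{E} \cdot \varphi^* \wh{\tau} = 0$. Since $\Delta_v$ contains no point above $0$,
\[ \wh{D}_A \cdot \wh{y} = \sum_v w_v \int g_{A,v}\, c_1(\wh{y})_v. \]
If $v$ is finite then $|t|_v = |\tau|_v$ on the connected set $\overline{\Delta}_v$, so $g_{A,v}$ is constant there. If $v$ is archimedean then $\frac12 \leq |t/\tau|_v \leq \frac32$ on $\overline{\Delta}_v$. Should $\overline{\Delta}_v$ miss the locus $|t|_v = r_v$, the function $g_{A,v}$ is either zero or $\log(r_v/|t|_v)$ throughout it. Otherwise $0 \leq g_{A,v} \leq \log 3$ on it. In each case $g_{A,v}$ differs from $g_{A,v}(y)$ by at most $\log 3$.

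As $\sum_v w_v g_{A,v}(y) = M(A)$, we get $|\wh{D}_A \cdot \wh{y} - M(A)| \leq \log 3$, and likewise for $A^c$. Therefore $\wh{E} \cdot \wh{F}$ is within $\log 3$ of $(1-\rho)M(A) - \rho M(A^c) = M(A) - \rho M$.
\end{proof}

\section{Assorted Tools}

\subsection{Level Covers}
\label{levelsec}

Let $x \in S(L)$, let $\ell$ be large, and let $\Lambda_\ell$ be as in Theorem \ref{mainthm}. Its reduction $\overline{\Lambda}_\ell$ is an $L$-point $y_\ell$, above $x$, of the finite \'etale $S_L$-scheme of subspaces of $\W/\ell$. Let $Y_\ell$ be the smooth completion of the connected component containing $y_\ell$. It is geometrically connected because it has an $L$-point. Its fibre is therefore the orbit $O_\ell = \Gamma \cdot \overline{\Lambda}_\ell$, and
\[ 2 \leq |O_\ell| \leq |\Gamma_\ell| \ll \ell^b. \]
Let $F_\ell \subset O_\ell$ be the set of fixed points of $T$. It is $\cD_L$-stable, and corresponds to the unramified points of $Y_\ell$ above $s_0$.

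\begin{lem}
\label{fixedlem}
We have $|F_\ell|/|O_\ell| \ll 1/\ell$.
\end{lem}

\begin{proof}
The ratio is the proportion of $g \in \Gamma_\ell$ for which $g^{-1} T g$ preserves $\overline{\Lambda}_\ell$. The conjugates of the non-trivial unipotent element $T$ generate the quasi-simple group $\Gamma_\ell$. Since $|O_\ell| \geq 2$, one of them does not preserve $\overline{\Lambda}_\ell$. So there are $w \in \overline{\Lambda}_\ell$ and a linear form $\phi$ vanishing on $\overline{\Lambda}_\ell$ such that $g \mapsto \phi(g^{-1} T g w)$ is not identically zero on $\bH_{\F_\ell}$.

This is a polynomial of bounded degree on a geometrically irreducible variety of dimension $b$ and bounded degree. It has $O(\ell^{b-1})$ zeros over $\F_\ell$, whereas $|\Gamma_\ell| \gg \ell^b$.
\end{proof}

\begin{lem}
\label{goodlem}
Let $v$ be a place of $L$ lying above neither $\Sigma$ nor $\ell$, and suppose that $x$ and $s_0$ have the same reduction at $v$. Then $y_\ell$ lies on a section of $Y_\ell \to \overline{S}$ over the punctured residue disc of $s_0$.
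\end{lem}

\begin{proof}
Let $\mathcal{O}$ be the ring of integers of the completed maximal unramified extension of $L_v$, and $p$ its residue characteristic. The sheaf $\W \otimes \Z_\ell$ is lisse on $Z = \operatorname{Spec} \mathcal{O}[[t]][1/t]$, and $x$ gives a point of $Z$. Every finite \'etale cover of $Z$ is tame along $t = 0$, since this divisor has generic characteristic zero. By Abhyankar's lemma \cite[XIII, \S5]{SGA}, the group $\pi_1(Z)$ is $\prod_{q \neq p} \Z_q(1)$ and is generated by geometric inertia at $s_0$. A topological generator thus acts on $\W_x \otimes \Z_\ell$ by a unipotent operator $T'$.

Put $j = \operatorname{ord}_v t(x) > 0$. By Kummer theory, the image of the inertia group of $L$ at $v$ contains $T'^j$. So $T'^j$ preserves $\Lambda_\ell$. Taking logarithms shows that $T'$ preserves $\Lambda_\ell \otimes \Q_\ell$, and hence the saturated module $\Lambda_\ell$. Thus $\overline{\Lambda}_\ell$ is fixed by $\pi_1(Z)$ and defines the required section.
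\end{proof}

\subsection{Separated Subspaces}

We use the following case of the classification of subgroups of classical groups which are transitive on subspaces \cite{LPS, GGP}. It is not needed for Theorem \ref{NLthm}.

\begin{thm}
\label{LPSthm}
Let $\ell$ be large in terms of $m$, and let $E$ be a non-degenerate symplectic or quadratic space of dimension $m$ over $\F_\ell$. In the symplectic case let $2 \leq u \leq m/2$. In the quadratic case let $m \geq 9$ and $2 \leq u \leq (m-3)/2$. A group of similitudes which is transitive on the totally isotropic subspaces of dimension $u$ contains $\Sp(E)$, respectively $\Omega(E)$.
\end{thm}

\begin{lem}
\label{seplem}
For large $\ell$ the following hold.
\begin{itemize}
\item[(i)] If $\bH = \SO(V)$ and some isotropic step has dimension at most $(m-3)/2$, then every line in $V/\ell$ is separated.
\item[(ii)] Under either hypothesis of Theorem \ref{openthm}, every subspace of $W/\ell$ which is not $\Gamma$-invariant is separated.
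\item[(iii)] If $\bH = \Sp(V)$, then every non-zero proper subspace of $V/\ell$ is separated.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $U$ be the reduction of the step. Here $m \geq 5$, so $\Omega(V/\ell)$ is transitive on the non-zero vectors of each norm. The non-degenerate space $U^\perp/U$ has dimension at least $3$, and so contains non-zero vectors of every norm, including zero. Hence the $\Gamma$-orbit of any line contains a line inside $U^\perp$. It also contains a line outside $U^\perp$, because $V/\ell$ is irreducible. Since $\cD$ preserves $U^\perp$, these two lines lie in different $\cD$-orbits.

(ii) There is an isotropic step whose dimension $u$ is as in Theorem \ref{LPSthm}. In the orthogonal case this is assumed. In the symplectic case, the step just below the middle weight has dimension $\sum \lfloor j/2 \rfloor$, where $j$ runs over the sizes of the Jordan blocks of $N$. Odd sizes occur with even multiplicity, so this sum equals $1$ only when $N$ has rank $1$. Let $U$ be the reduction of the step.

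Let $D$ be the image of $\cD$ in the group of similitudes of $V/\ell$, and put $G = D\Gamma_\ell$. Let $J \subset G$ be the stabilizer of the given subspace. If the subspace is not separated, then $G = DJ = JD$. As $D$ fixes $U$, we get $J \cdot U = G \cdot U$. By Witt's theorem this is the set of all totally isotropic subspaces of dimension $u$. Theorem \ref{LPSthm} gives $\Gamma_\ell \subset J$, so the subspace is $\Gamma$-invariant.

(iii) If $N$ has rank at least $2$, apply (ii). Otherwise $\cD$ preserves the line $\operatorname{im} N$. Since $\Sp(V/\ell)$ is transitive on lines, some translates of the subspace contain this line and others do not.
\end{proof}

\section{Proofs of the General Theorems}

\subsection{Proof of Theorem \ref{mainthm}}

Put $k = b+2$, so that $\kappa = (2b+3)k$, and put $\tau = t(x)$. Since $h(x) \ll 1 + h(\tau)$, it suffices to derive a contradiction from
\begin{equation}
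\label{large}
h(\tau) \geq C \lambda^{\kappa},
\end{equation}
where $C$ and $\lambda_0$ are sufficiently large constants. In particular $\tau \notin B$. Let $\mathcal{L}$ be the given set of primes.

\vspace{0.5em}
\noindent \textbf{A measure on the places.} For $I \subset \mathcal{L}$ with $|I| \leq k$, let $Y_I$ be the normalized fibre product over $\overline{S}$ of the $Y_\ell$ with $\ell \in I$. It is geometrically connected by Lemma \ref{strongapprox}, and the $y_\ell$ define a point $y_I \in Y_I(L)$. We include the case $Y_\varnothing = \overline{S}_L$, with the point $x$.

The operator $T$ has order $\ell$ modulo $\ell$. So the ramification indices of $Y_I \to \PP^1$ above $0$ divide $\prod_{\ell \in I} \ell$. All these maps are therefore admissible for a single pair
\[ n \ll \lambda^{bk}, \qquad e \ll \lambda^k. \]
We use this pair in \S\ref{coversec}. By (\ref{Rbounds}) and (\ref{large}) we have $M \geq h(\tau)/2$ and $R' \ll h(\tau)$. Hence
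\begin{equation}
\label{error}
\frac{\log 3 + \sqrt{nRR'}}{M} \ll \sqrt{\frac{n^2 e}{h(\tau)}} \ll \lambda^{-k}.
\end{equation}

Let $\cN$ be the finite set of places at which $|\tau|_v < r_v$ and the branch of $x$ is $s_0$. Give it the positive measure
\[ \mu(v) = \frac{\delta w_v}{M} \log \frac{r_v}{|\tau|_v}. \]
For a $\cD_L$-stable set $A_\ell \subset O_\ell$, let $[A_\ell] \subset \cN$ be the set of places at which the branch of $y_\ell$ is a $T$-orbit contained in $A_\ell$. The branch of $y_I$ maps to the branch of $y_\ell$ for each $\ell \in I$. Apply Proposition \ref{equidist} to $Y_I$ and to the points above $s_0$ given by $\prod_{\ell \in I} A_\ell$. By \S\ref{cuspsec} and (\ref{error}),
\begin{equation}
\label{indep}
\mu\left( \bigcap_{\ell \in I} [A_\ell] \right) = \prod_{\ell \in I} \frac{|A_\ell|}{|O_\ell|} + O(\lambda^{-k}) \qquad (|I| \leq k).
\end{equation}
For $I = \varnothing$ this says that $\mu(\cN) = 1 + O(\lambda^{-k})$.

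\vspace{0.5em}
\noindent \textbf{Discarding the good places.} Let $\cN_\Sigma \subset \cN$ consist of the places above $\Sigma$, so that $|\cN_\Sigma| \leq s$. At any other $v \in \cN$, the point $x$ has the same reduction as $s_0$. Indeed, $t^{-1}\{|t|_v < 1\}$ is the disjoint union of the residue discs of the zeros of $t$. If moreover $v \nmid \ell$, then Lemma \ref{goodlem} shows that the branch of $y_\ell$ is unramified, so $v \in [F_\ell]$.

Choose $k+1 = b+3$ primes in $\mathcal{L}$. A place divides at most one of them. So $\cN \setminus \cN_\Sigma$ is covered by $k+1$ sets of the form $\bigcap_{\ell \in I} [F_\ell]$ with $|I| = k$. By (\ref{indep}) and Lemma \ref{fixedlem},
\begin{equation}
\label{goodmass}
\mu(\cN \setminus \cN_\Sigma) \ll \lambda^{-k}.
\end{equation}

\vspace{0.5em}
\noindent \textbf{Too many independent events.} For $\ell \in \mathcal{L}$, let $A_\ell$ be the intersection of $O_\ell$ with the $\cD$-orbit of one of its elements. It is non-empty and $\cD_L$-stable. It is a proper subset because $\overline{\Lambda}_\ell$ is separated. So $\rho_\ell = |A_\ell|/|O_\ell|$ satisfies
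\[ \rho_\ell(1 - \rho_\ell) \geq \frac{1}{2|O_\ell|} \gg \lambda^{-b}. \]
In $L^2(\cN_\Sigma, \mu)$ consider the constant function $1$ and the functions $\mathbf{1}_{[A_\ell]} - \rho_\ell$. By (\ref{indep}) for $|I| \leq 2$ and by (\ref{goodmass}), each entry of their Gram matrix is within $O(\lambda^{-b-2})$ of the corresponding entry of
\[ \operatorname{diag}\big(1, (\rho_\ell(1-\rho_\ell))_{\ell \in \mathcal{L}}\big). \]
There are $O(\lambda)$ functions. So in each row the off-diagonal entries have absolute values summing to $O(\lambda^{-b-1})$, while the diagonal entry is $\gg \lambda^{-b}$. For $\lambda_0$ large the matrix is strictly diagonally dominant, hence invertible. The functions are then linearly independent, and
\[ |\mathcal{L}| + 1 \leq |\cN_\Sigma| \leq s. \]
This contradicts $|\mathcal{L}| \geq s$, and proves the first assertion.

For the second, note that $s \ll [L:K]$. By Chebyshev's estimates, $[\lambda, 2\lambda]$ contains enough primes when $\lambda$ is a large constant multiple of $[L:K] \log(2[L:K])$. For this choice $\lambda^\kappa \ll [L:K]^{\kappa+1}$. \qed

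\subsection{Proof of Theorem \ref{openthm}}

Take $\W = \End(\V)$ and $L = K(x)$, and choose $\lambda$ as in the last paragraph. Suppose the conclusion fails for every prime $\ell \in [\lambda, 2\lambda]$. We show that $h(x) \ll (\deg x)^{\kappa+1}$.

Let $\mathfrak{h}$ be the Lie algebra of $\bH$. The group $\Gal_L$ acts on $\V_x \otimes \Q_\ell$ by similitudes, so the Lie algebra of its image lies in $\mathfrak{h}_{\Q_\ell} \oplus \Q_\ell$. Let $\mathfrak{m}_\ell$ be its projection to $\mathfrak{h}_{\Q_\ell}$. This subspace is $\Gal_L$-stable. It is proper, since otherwise the derived algebra of the image would be $\mathfrak{h}_{\Q_\ell}$ and the conclusion would hold.

It is also non-zero. Otherwise an open subgroup of $\Gal_L$ would act by scalars, and $\V_x \otimes \Q_\ell$ would have a single Hodge-Tate weight at a place above $\ell$. Now $\V_x$ is the common kernel of maps induced by algebraic correspondences, built from the Lefschetz operator and the Gysin map to a smooth completion of $X$. By the functorial Hodge-Tate decomposition \cite{Fa}, $\V$ would have a single Hodge type. Then $Q$ would be definite and $\Gamma$ finite, which is false.

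Put $\Lambda_\ell = \mathfrak{m}_\ell \cap (\W_x \otimes \Z_\ell)$ and $\mathfrak{h}_{\Z} = \mathfrak{h} \cap W$. The reduction of $\Lambda_\ell$ is a non-zero proper subspace of $\mathfrak{h}_{\Z}/\ell$. The group $\Gamma$ acts absolutely irreducibly on $\mathfrak{h}$, so it spans a subring of finite index in $\End(\mathfrak{h}_{\Z})$. It therefore acts irreducibly on $\mathfrak{h}_{\Z}/\ell$ for large $\ell$. Thus $\overline{\Lambda}_\ell$ is not $\Gamma$-invariant, and it is separated by Lemma \ref{seplem}(ii). Theorem \ref{mainthm} now applies. \qed

\section{Applications}

In both applications we use Minkowski's theorem that the order of a finite subgroup of $\GL_r(\Q)$ is bounded in terms of $r$.

\subsection{The Noether-Lefschetz Locus}

\begin{proof}[Proof of Theorem \ref{NLthm}]
Since $\Gamma$ is infinite we have $h^{2,0} \geq 1$. Thus $m \geq 7$, and we are in Situation \ref{sit}. Let $U$ be the lowest non-zero step of the weight filtration. It is isotropic. In the limit mixed Hodge structure \cite{Sch} it has type $(0,0)$ if $N^2 \neq 0$, and types $(1,0)$ and $(0,1)$ otherwise. As $\operatorname{Gr}_F^0$ has dimension $h^{0,2}$, we get
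\[ \dim U \leq 2h^{2,0} \leq (m-3)/2. \]

Let $x$ be a Noether-Lefschetz point and $w \in \V_x$ an indivisible Hodge class. By the Lefschetz $(1,1)$ theorem, $w$ is the class of a divisor, which may be taken over $\Qb$. The Galois group acts on the N\'eron-Severi lattice through a finite group. So there is an extension $L$ of $K(x)$ of bounded degree such that $\Lambda_\ell = \Z_\ell w$ is $\Gal_L$-stable for every $\ell$. Its reduction is a line, which is separated for all large $\ell$ by Lemma \ref{seplem}(i). The threshold for $\ell$ does not depend on $w$. Theorem \ref{mainthm} with $\W = \V$ gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pencilcor}]
The primitive cohomology of a surface of degree $d$ has
\[ h^{1,1} - 2h^{2,0} = (d^3 - 4d + 3)/3 \geq 17. \]
For general $F$, the total space of the pencil has only ordinary double points near the fibre $x = 0$. A small resolution is semistable there. Its central fibre consists of two simply connected surfaces meeting along a smooth plane curve $E$ of degree $d-1$. By the Clemens-Schmid sequence, $N^2 = 0$ and $\operatorname{im} N \simeq H^1(E)$. This has dimension $(d-2)(d-3) \geq 2$, so the local monodromy has infinite order.

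It remains to identify $\bH$. Let $U_d$ be the space of smooth surfaces of degree $d$, and project it from the point $[G_1 G_{d-1}]$. Over a dense Zariski open set this projection is a topological fibration. The fundamental group of the preimage of that set surjects onto $\pi_1(U_d)$. So the monodromy group of a general fibre is normal in that of $U_d$, whose Zariski closure contains $\SO(V)$ by \cite{Be}. It is infinite by the previous paragraph, so $\bH = \SO(V)$. Theorem \ref{NLthm} applies. The step $\operatorname{im} N$ also satisfies the hypothesis of Theorem \ref{openthm}.
\end{proof}

\subsection{Splittings}

\begin{proof}[Proof of Theorem \ref{splitthm}]
The absolute Hodge endomorphisms of $\V_{x,\Q}$ form a $\Q$-vector space of dimension at most $m^2$. The group $\Gal_{K(x)}$ acts on it through a finite quotient, compatibly with all $\ell$-adic realizations \cite[Prop. 2.9]{De}. So over an extension $L$ of bounded degree the given idempotent $\epsilon$ commutes with Galois for every $\ell$. The module
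\[ \Lambda_\ell = (\operatorname{im} \epsilon \cap \V_x) \otimes \Z_\ell \]
is then saturated, $\Gal_L$-stable, non-zero and proper. Its reduction is separated for all large $\ell$ by Lemma \ref{seplem}(iii). Theorem \ref{mainthm} with $\W = \V$ completes the proof.
\end{proof}

\end{document}
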